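# Every mixed motive occurs in the homotopy of a smooth projective variety

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the homology of any pair of quasi-projective varieties over a subfield of $\mathbb C$ is, up to a Tate twist, a direct summand of the rational homotopy groups of a smooth projective rational variety. This holds for mixed Hodge structures, Galois representations and Nori motives. We also prove that the Galois group of mixed Tate motives over $\mathbb Z$ acts faithfully on the rational homotopy types of the simply connected spaces $\overline M_{0,n}$. Finally, $\overline M_{g,n}$ is not mixed Hodge formal for any $g\ge0$ and $n\ge31$. The obstruction is $\zeta(3)$.

## 1. Introduction

A smooth projective variety has pure cohomology, and its rational homotopy type is formal [DGMS]. The homotopy type nevertheless carries a mixed Hodge structure [Mo, Ha, NA] and a motivic Galois action [Iw], and these are not determined by cohomology. Magalhães [M1] calls a variety *mixed Hodge formal* if its mixed Hodge diagram is quasi-isomorphic to its cohomology. The underlying question is how much mixed information a simply connected smooth projective variety can contain.

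### Previous results

* Carlson, Clemens and Morgan [CCM] found Abel–Jacobi invariants in the mixed Hodge structure on $\pi_3$.
* Placini, Stelzig and Zoller [PSZ1] found the logarithm of a cross-ratio as a triple ABC-Massey product on a blow-up of $\mathbb P^3$. Such products obstruct *strong formality* in the sense of [MS]. See [MMS] for Calabi–Yau examples.
* Magalhães [M1, M2] constructed a sequence of obstructions $\theta_3,\theta_4,\dots$ to mixed Hodge formality, and related the two phenomena above to $\theta_3$ and $\theta_4$. The simply connected projective counterexamples known to me are all detected by these two classes.
* Smooth complete toric varieties, homogeneous compact Kähler manifolds [PSZ2] and compact hyperkähler manifolds [Co] are strongly formal.
* The cohomology of $\overline M_{0,n}$ is Koszul [Do]. Hence its homotopy groups are pure, and its mixed Hodge formality is equivalent to its mixed Hodge coformality [M1]. Whether these properties hold is not decided in [M1]. The Grothendieck–Teichmüller group acts nontrivially on the profinite operad formed by these spaces [BHR]. The faithfulness theorems of Belyi and Brown [Br] concern instead the fundamental group of the open curve $M_{0,4}$.

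### New results

Varieties are reduced and quasi-projective over a field $k\subset\mathbb C$. Homology and homotopy groups have rational coefficients. Let $\mathcal T$ be any one of the following categories: mixed Hodge structures, Nori motives over $k$, or $\ell$-adic representations of $\operatorname{Gal}(\bar k/k)$. In the last case coefficients are extended to $\mathbb Q_\ell$.

**Theorem A.** *Let $Y$ be a variety over $k$ and $Z\subset Y$ a closed subvariety. There are a smooth projective rational variety $X$ over $k$, a point $x\in X(k)$, and integers $d,t$ such that, for every $i\geq 0$,*
$$H_i(Y,Z)(t)\ \text{ is a direct summand of }\ \pi_{i+d}(X,x)\ \text{ in }\mathcal T .$$

Some twist is necessary, since the weights of $\pi_m(X)$ lie in $[2-2m,-m]$.

**Corollary.** *Every Nori motive over $k$ is a Tate twist of a subquotient of a homotopy group of a smooth projective rational variety. The motivic Galois group of $k$ acts faithfully on these homotopy groups.*

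By contrast, its unipotent radical acts trivially on the cohomology of all smooth projective varieties.

Let $\mathrm{MT}(\mathbb Z)$ be the category of mixed Tate motives over $\mathbb Z$ [DG], and let $G$ be its Tannakian group for the Betti fibre functor. It is an extension of $\mathbb G_m$ by a free pro-unipotent group with one generator in each degree $3,5,7,\dots$. Its natural action on the rational homotopy type of $\overline M_{0,n}$ is recalled in §6.

**Theorem B.**

1. *The cohomology groups of torsors under split tori over the spaces $\overline M_{0,n}$ generate the Tannakian category $\mathrm{MT}(\mathbb Z)$.*
2. *Let $K$ be a field of characteristic zero and $1\ne\gamma\in G(K)$. For all large $n$, the automorphism of $A_{PL}(\overline M_{0,n}(\mathbb C))\otimes K$ defined by $\gamma$ is not the identity in the homotopy category of commutative dg algebras.*

The unipotent radical of $G$ therefore acts faithfully on these homotopy types, although it acts trivially on all their cohomology and homotopy groups.

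**Theorem C.** *For all $g\ge0$ and $n\ge31$, the coarse moduli space $\overline M_{g,n}$ is not mixed Hodge formal, even over $\mathbb R$. For $n\ge31$, the manifold $\overline M_{0,n}$ is neither strongly formal nor mixed Hodge coformal.*

I do not claim that $31$ is optimal.

### Method

The cohomology of a torus torsor over $X$ depends only on the homotopy type of $X$ and on classes in $H^2(X)$. In §3 we show that such torsors over smooth projective varieties contain arbitrary relative cohomology groups. In §4 a blow-up moves these groups into homotopy. In §5 we carry out the construction of §3 on a contraction of $\overline M_{0,n}$.

Several ideas have antecedents. The use of blow-ups goes back to [CCM], and §3 is modelled on Hochster's formula for moment-angle complexes [BP]. Deformation spaces appear as suspensions in [ADØ]. The contractions in §5 follow Hassett's use of weights [Has]. The link between configuration spaces and $\pi_1$ in §6 is in the spirit of Moriyama [Mor].

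## 2. Conventions and standard facts

**Motives.** We use the categories $\mathrm{DM}(S)$ of rational motives with their six operations [CD]. The unit is $\mathbf 1$. For $a:Y\to\operatorname{Spec}k$ and a closed subvariety $Z$ with open complement $j$, put $h(Y,Z)=a_*j_!\mathbf 1$. Its realization in $\mathcal T$ has cohomology $H^*(Y,Z)$; see [HM, Tu]. For divisors $A,B\subset V$, we write $h(V-A,B)$ for $h(V\setminus A,B\setminus A)$. A reader interested only in Hodge theory can use mixed Hodge modules in §3 and §5.

**Homotopy groups.** We need only the following property.

> **(H)** For a smooth pointed $k$-variety $(X,x)$ with $X(\mathbb C)$ simply connected, $\pi_m(X,x)$ is an object of $\mathcal T$. It is functorial for pointed morphisms, and the Hurewicz map is a morphism in $\mathcal T$.

For Hodge structures see [Ha, NA], and for Galois representations see [AM]. For Nori motives, apply the Nori realization [Tu] to Iwanari's cotangent motive [Iw, §7]. The dual of the Hurewicz map is then induced by the universal derivation.

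**Torsors.** The *torsor* of line bundles $L_1,\dots,L_s$ on $X$ is the fibre product $\tau:T\to X$ of the complements of their zero sections.

* **(T1)** The object $\tau_*\mathbf 1$ commutes with base change, and $\tau_*\tau^*F\cong\tau_*\mathbf 1\otimes F$. Both statements are Zariski local and hold for a trivial torsor. They also hold for proper maps. Hence the Künneth formula holds for fibre products of maps that are a torsor followed by a proper map.
* **(T2)** For $s=1$, the objects $\tau_*\mathbf 1$ and $\tau_!\mathbf 1$ are the cone and the fibre of $c_1(L_1):\mathbf 1(-1)[-2]\to\mathbf 1$. In general, therefore, $\tau_!\mathbf 1\cong\tau_*\mathbf 1[-s]$.
* **(T3)** Pushing $T$ out along an isogeny of tori does not change its rational cohomology.

If $H^1(X)=0$ and the classes $c_1(L_j)$ are linearly independent, then $H^1(T)=0$. We call such a torsor *nondegenerate*.

## 3. Relative cohomology inside torus torsors

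Let $\Sigma$ be the blow-up of $\mathbb A^1\times\mathbb P^1$ at $(0,0)$. The exceptional curve and the section at infinity form a basis of $\operatorname{Pic}\Sigma$. By the Cox description of this toric surface, their torsor is
$$\widehat\Sigma=\{(u,v,y_0,y_1)\in\mathbb A^4:\ (y_0,y_1)\ne0,\ (v,y_0)\ne0,\ (u,y_1)\ne0\}.$$
The map to $\mathbb A^1\times\mathbb P^1$ is $(uv,[uy_0:y_1])$.

**Lemma 3.1.** *Let $S$ be smooth, and let $s:S\to\mathbb A^1$ have as zero scheme a smooth divisor $\iota:D\to S$. Let $j$ be the inclusion of its complement, and let $q:S\times_{\mathbb A^1}\widehat\Sigma\to S$ be the projection. Then each of*
$$j_!\mathbf 1(-1)[-1]\qquad\text{and}\qquad j_*\mathbf 1(-2)[-3]$$
*is a direct summand of $q_*\mathbf 1$.*

*Proof.* Let $Q=\{uv=s\}\subset S\times\mathbb A^2$, with projection $p:Q\to S$. The variety $Q$ is smooth. The source of $q$ is open in $Q\times\mathbb A^2$ and contains the section $y_0=y_1=1$. So $p_*\mathbf 1$ is a summand of $q_*\mathbf 1$.

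The divisor $\{u=0\}\subset Q$ is $D\times\mathbb A^1$, and its complement is $S\times\mathbb G_m$. The Gysin triangle is
$$p_*\mathbf 1\longrightarrow\mathbf 1\oplus\mathbf 1(-1)[-1]\xrightarrow{\ \partial\ }\iota_*\mathbf 1(-1)[-1].$$
The map $\partial$ vanishes on the first summand, because the unit lifts to $p_*\mathbf 1$. On the second summand it is an element of $\operatorname{Hom}(\mathbf 1,\iota_*\mathbf 1)=H^0(D,\mathbb Q)$. This element is the residue of $du/u$, which is $1$. The fibre of the restriction $\mathbf 1\to\iota_*\mathbf 1$ is $j_!\mathbf 1$. Thus $p_*\mathbf 1\cong\mathbf 1\oplus j_!\mathbf 1(-1)[-1]$, which proves the first claim.

The map $q$ is a rank two torsor followed by a proper map. By (T2), $j_!\mathbf 1(-1)[-3]$ is a summand of $q_!\mathbf 1$. Apply $\underline{\operatorname{Hom}}(-,\mathbf 1)$. We find that $j_*\mathbf 1(1)[3]$ is a summand of $q_*q^!\mathbf 1$. The source and target of $q$ are smooth and their dimensions differ by three, so $q^!\mathbf 1=\mathbf 1(3)[6]$. The second claim follows. ∎

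We globalize this using the following data.

* A smooth, projective, geometrically connected variety $V$, with $\operatorname{Pic}V$ free of finite rank.
* A strict normal crossing divisor $D\subset V$ with irreducible components $D_1,\dots,D_r$, such that $\operatorname{Pic}(V\setminus D)=0$.
* For each $i$, a $\mathbb P^1$-bundle $R_i\to V$ with a section $\sigma_i$, and a section $\nu_i$ of $R_i|_{D_i}$ disjoint from $\sigma_i$.

Let $C_i$ be the blow-up of $R_i$ along $\nu_i$, with exceptional divisor $E_i$. Put
$$P=C_1\times_V\dots\times_VC_r .$$
Let $\widehat P\to P$ be the torsor of the pullbacks of a basis of $\operatorname{Pic}V$ and of all the bundles $\mathcal O(E_i)$ and $\mathcal O(\sigma_i)$.

**Proposition 3.2.** *The variety $P$ is smooth, projective and birational to $V\times(\mathbb P^1)^r$. The bundles defining $\widehat P$ form a basis of $\operatorname{Pic}P$. Write $D=A\cup B$, where $A$ consists of $a$ components and $B$ of the remaining $b$ components. Then*
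$$h(V-A,B)(-2a-b)[-3a-b]\quad\text{is a direct summand of}\quad h(\widehat P).$$

*Proof.* **Step 1: reduction to the local model.** Let $\tau:\widehat V\to V$ be the torsor of the chosen basis of $\operatorname{Pic}V$. Then $\operatorname{Pic}\widehat V=0$. By Jouanolou's trick there is an affine space bundle $S\to\widehat V$ with $S$ affine, and $\operatorname{Pic}S=0$. A subscript $S$ will denote pullback to $S$.

Each $D_{i,S}$ is the zero scheme of a function $s_i$. The complement of $\sigma_i$ in $R_{i,S}$ is a torsor under a line bundle, so it is isomorphic to $S\times\mathbb A^1$. The section $\nu_i$ becomes the graph of a function on $D_{i,S}$. Extend this function to $S$ and translate by it. We obtain $R_{i,S}=S\times\mathbb P^1$, with $\sigma_i=\infty$ and $\nu_i=D_{i,S}\times\{0\}$. Therefore
$$P_S\cong S\times_{\mathbb A^r}\Sigma^r,\qquad \widehat P\times_{\widehat V}S\cong S\times_{\mathbb A^r}\widehat\Sigma^{\,r}.\tag{1}$$

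At each point of $S$, those $s_i$ that vanish have independent differentials. Also, $\Sigma$ is smooth and $\Sigma\to\mathbb A^1$ is smooth over $\mathbb G_m$. So $P_S$ is smooth, and hence so is $P$. The same argument applies to $C_1\times_V\dots\times_VC_{i-1}$ and to its restriction over $D_i$. Thus $P$ is built from $V$ by alternately taking a $\mathbb P^1$-bundle and blowing up a smooth connected centre of codimension two. This gives the first two assertions.

**Step 2: the Künneth formula.** Let $q:S\times_{\mathbb A^r}\widehat\Sigma^{\,r}\to S$ be the projection. Let $j_i$, $j_A$ and $j_B$ be the inclusions of the complements of $D_{i,S}$, $A_S$ and $B_S$. By (T1) and Lemma 3.1, $q_*\mathbf 1$ has the summand $F(-2a-b)[-3a-b]$, where
$$F=\bigotimes_{D_i\subset A}j_{i*}\mathbf 1\ \otimes\bigotimes_{D_i\subset B}j_{i!}\mathbf 1 .$$
The second tensor product is $j_{B!}\mathbf 1$.

Consider the natural map $j_{i*}\mathbf 1\otimes F'\to j_{i*}j_i^*F'$. By purity and transversality, it is an isomorphism when $F'$ is the constant motive on $S$, or on an intersection of components other than $D_{i,S}$. It is therefore an isomorphism on the triangulated category generated by the Tate twists of these objects. That category contains every tensor product of factors of $F$ with index different from $i$.

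Adding the components of $A$ one at a time gives $F\cong j_{A*}j_A^*j_{B!}\mathbf 1$. By (1) and homotopy invariance, $h(\widehat P)$ has the summand
$$h(\widehat V-\tau^{-1}A,\ \tau^{-1}B)(-2a-b)[-3a-b].$$

**Step 3: removing $\tau$.** Work over $V\setminus A$, and let $j:V\setminus D\to V\setminus A$ be the inclusion. By (T1) and the projection formula,
$$\tau_*\tau^*j_!\mathbf 1\cong\tau_*\mathbf 1\otimes j_!\mathbf 1\cong j_!j^*\tau_*\mathbf 1 .$$
The torsor $\tau$ is trivial over $V\setminus D$, so this object has $j_!\mathbf 1$ as a summand. Hence $h(V-A,B)$ is a summand of $h(\widehat V-\tau^{-1}A,\tau^{-1}B)$. ∎

## 4. From torsors to homotopy groups

**Lemma 4.1.** *Let $\phi$ be a pointed self-map of a simply connected space of finite type. Suppose that $\phi$ acts by $2$ on reduced rational homology in degrees $\le n$. For $2\le m<n$, the Hurewicz map sends the generalized $2$-eigenspace of $\phi$ in $\pi_m$ isomorphically onto $H_m$.*

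*Proof.* Take the minimal Quillen model $(\mathbb L(E),d)$ of the space [FHT]. Here $E_{m-1}=\widetilde H_m$ and $H_{m-1}(\mathbb L(E))=\pi_m$. The Hurewicz map is induced by the projection $\mathbb L(E)\to(E,0)$.

Represent $\phi$ by an endomorphism of this model. It preserves the filtration by bracket length. In degrees $\le n-1$ it acts by $2^l$ on the graded piece of length $l$. In these degrees its generalized $2$-eigenspace is thus a direct summand of the complex, and it projects isomorphically onto $E$. Now take homology. ∎

**Proposition 4.2.** *Let $P$ be smooth, projective and geometrically connected. Let $T$ be the torsor of very ample bundles $L_1,\dots,L_s$. Use these bundles to embed $P$ in $(\mathbb P^N)^s$, and let $X$ be the blow-up of $(\mathbb P^N)^s$ along $P$. If $N$ is large, there is a point $x\in X(k)$ such that $H_j(T)(1)$ is a direct summand of $\pi_{j+2}(X,x)$ in $\mathcal T$ for all $j\ge1$.*

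*Proof.* Put $\Theta=(\mathbb A^{N+1}\setminus0)^s$. It is $2N$-connected. The preimage of $P$ in $\Theta$ is $T$. Let $I$ be its ideal sheaf and $c=sN-\dim P$ its codimension. For $e=1,2$ put
$$\mathcal D_e=\operatorname{Spec}_\Theta\mathcal O_\Theta[t,\,t^{-e}I].$$
Then $\mathcal D_1$ is the deformation to the normal bundle of $T$, and $\mathcal D_2$ is its base change along $t\mapsto t^2$. Both are smooth over $\mathbb A^1$. In both, the locus $t\ne0$ is $\Theta\times\mathbb G_m$ and the locus $t=0$ is the normal bundle of $T$. The ideal generated by $t^{-e}I$ cuts out a copy of $T\times\mathbb A^1$.

Fix $y\in(\Theta\setminus T)(k)$ and use $(y,1)$ as base point. There are two pointed morphisms
$$\alpha,\beta:\mathcal D_2\longrightarrow\mathcal D_1 .$$
The map $\alpha$ comes from the inclusion of algebras, and $\beta$ is the base change map. On $\Theta\times\mathbb G_m$ and on $T\times\mathbb A^1$, the map $\alpha$ is the identity and $\beta$ is $(z,t)\mapsto(z,t^2)$.

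The group $\pi_1(\Theta\times\mathbb G_m)$ is generated by a meridian of the divisor $t=0$. So both $\mathcal D_e$ are simply connected. By the Thom isomorphism, the inclusion
$$(T\times\mathbb A^1,\ T\times\mathbb G_m)\longrightarrow(\mathcal D_e,\ \Theta\times\mathbb G_m)$$
is a homology isomorphism. It follows that $\alpha$ is a homotopy equivalence. The Gysin sequence gives $H_2(\mathcal D_1)=0$, since $T$ is connected. It also gives isomorphisms in $\mathcal T$
$$H_m(\mathcal D_1)\cong H_{m-2}(T)(1)\qquad(3\le m\le2N).$$
The map $\beta_*\alpha_*^{-1}$ acts by $2$ on these groups, because squaring acts by $2$ on $H_2(\mathbb A^1,\mathbb G_m)$.

By (H), $\beta_*\alpha_*^{-1}$ is an endomorphism of $\pi_m(\mathcal D_1)$ in $\mathcal T$. Its generalized $2$-eigenspace is therefore a direct summand in $\mathcal T$. By Lemma 4.1 and (H), this summand is isomorphic to $H_{m-2}(T)(1)$ for $3\le m<2N$.

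Finally, put $\mathcal D^\circ=\mathcal D_1\setminus(T\times\mathbb A^1)$. Its inclusion in $\mathcal D_1$ is an isomorphism on $\pi_m$ for $m\le2c-2$. The grading of the extended Rees algebra $\mathcal O_\Theta[t,t^{-1}I]$ makes $\mathcal D^\circ$ a $\mathbb G_m$-torsor over $\operatorname{Bl}_T\Theta$. In turn, $\operatorname{Bl}_T\Theta$ is a $\mathbb G_m^s$-torsor over $X$. Let $x$ be the image of the base point. Then
$$\pi_m(X,x)\cong\pi_m(\mathcal D^\circ)\cong\pi_m(\mathcal D_1)\quad\text{in }\mathcal T\qquad(3\le m\le2c-2).$$
Since $H_*(T)$ is bounded and independent of $N$, a large $N$ works for all $j$. ∎

### Proof of Theorem A

By Jouanolou's trick we may assume that $Y$ is a closed subvariety of $\mathbb A^e$, different from $\mathbb A^e$. Put
$$Y'=(Y\times0)\cup(Z\times\mathbb A^1)\cup(\mathbb A^e\times1)\subset\mathbb A^{e+1}.$$
The sequence of a triple, excision and homotopy invariance give isomorphisms in $\mathcal T$
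$$H_{i+1}(\mathbb A^{e+1},Y')\cong H_i(Y',\mathbb A^e\times1)\cong H_i\big((Y\times0)\cup(Z\times\mathbb A^1),\,Z\times1\big)\cong H_i(Y,Z).$$

By Hironaka's theorem there is a sequence of blow-ups with smooth centres $\rho:V\to\mathbb P^{e+1}$ with the following properties. It is an isomorphism over $\mathbb A^{e+1}\setminus Y'$, and the complement $D$ of this open set in $V$ is a strict normal crossing divisor. Then $\operatorname{Pic}V$ is free of finite rank and $\operatorname{Pic}(V\setminus D)=0$.

Let $A$ be the preimage of the hyperplane at infinity, and let $B$ be the union of the other components of $D$. Excision for the proper map $V\setminus A\to\mathbb A^{e+1}$ gives
$$H_{i+1}(V-A,B)\cong H_{i+1}(\mathbb A^{e+1},Y')\cong H_i(Y,Z).$$

Apply Proposition 3.2 with $R_i=V\times\mathbb P^1$, $\sigma_i=\infty$ and $\nu_i=0$. Then $H_i(Y,Z)(2a+b)$ is a summand of $H_{i+3a+b+1}(\widehat P)$. Choose very ample bundles that form a basis of $\operatorname{Pic}P\otimes\mathbb Q$. By (T3), their torsor has the same homology as $\widehat P$. Proposition 4.2 now proves the theorem, with $d=3a+b+3$ and $t=2a+b+1$. ∎

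### Proof of the Corollary

Every Nori motive is a Tate twist of a subquotient of a finite sum of objects $H_i(Y,Z)$ with $Y$ affine [HM]. We can make all the degrees $i$ equal by taking products with $(\mathbb A^1,\{0,1\})$. Taking a disjoint union then reduces the sum to one term, and Theorem A applies. Faithfulness follows because $\pi_2(\mathbb P^1)=\mathbb Q(1)$. ∎

## 5. Torsors over $\overline M_{0,n}$

Let $k=\mathbb Q$ and $V=\overline M_{0,m+3}$, with $m\ge1$. Call one of the markings $\infty$. The boundary divisors $D_I$ are indexed by the sets $I$ of markings with $\infty\notin I$ and $2\le|I|\le m+1$. Their number is
$$r=2^{m+2}-m-4 .$$
They have strict normal crossings, and $\operatorname{Pic}V=H^2(V(\mathbb C),\mathbb Z)$ is free [Ke]. Their complement is open in $\mathbb A^m$, so it has trivial Picard group.

Let $\pi:\mathcal C=\overline M_{0,m+4}\to V$ be the universal curve. Over the divisor of a partition $J\sqcup J^c$, it is the union of two divisors $\mathcal E_J$ and $\mathcal E_{J^c}$. These are swept out by the two sides of the node.

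**Lemma 5.1.** *For each $I$ there are a $\mathbb P^1$-bundle $R\to V$, a section $\sigma$, a section $\nu$ of $R|_{D_I}$ disjoint from $\sigma$, and a $V$-morphism $\mathcal C\to\operatorname{Bl}_\nu R$ which is an isomorphism over $M_{0,m+3}$.*

*Proof.* Give the markings positive weights $w_j$ of total $2$, such that no subset has weight $1$ and
$$w(I)<1<w(I)+w_j\qquad\text{for all }j\notin I.$$
Such weights are obtained by perturbing the weights $1/|I|$ on $I$ and $1/|I^c|$ on $I^c$. Call a set of markings *heavy* if its weight exceeds $1$, and *light* otherwise.

Each node of a stable curve has exactly one heavy side, and two disjoint sets cannot both be heavy. So each stable curve has a unique *central component*, which lies on the heavy side of every node.

For a curve in $D_I$, the central component is the component $\Gamma$ adjacent to the node $I|I^c$ on the side of $I^c$. Indeed, at any node, the side containing $\Gamma$ either contains $I^c$ or strictly contains $I$.

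Let $\sigma_\infty\subset\mathcal C$ be the marking $\infty$, and put
$$L=\mathcal O\Big(\sigma_\infty+\sum_{J\ni\infty,\ J\text{ light}}\mathcal E_J\Big).$$
Consider a fibre with a node $J|J^c$. The bundle $\mathcal O(\mathcal E_J)$ has degree $-1$ on the adjacent component on the side of $J$. It has degree $1$ on the other adjacent component, and degree $0$ on the rest. The nodes that contribute to $L$ are exactly those on the path from $\infty$ to the central component. Hence $L$ has degree $1$ on the central component and degree $0$ on all the others.

On each fibre, $L$ is therefore globally generated, with $h^0=2$ and $h^1=0$. It defines a morphism $f:\mathcal C\to R=\mathbb P(\pi_*L)$. On each fibre, $f$ is an isomorphism on the central component and contracts the other components. Let $\sigma=f\circ\sigma_\infty$, and let $\nu$ be the image of the node $I|I^c$. These sections are disjoint, because over $D_I$ they are the images of distinct special points of $\Gamma$.

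By the universal property of blowing up, it remains to show that $f^{-1}(\nu)=\mathcal E_I$ as schemes. The equality holds as sets. Locally $\nu$ has ideal $(s,y)$, where $s$ is an equation of $D_I$ and $y$ is a fibre coordinate. Away from the node, $\pi^*s$ already generates the ideal of $\mathcal E_I$.

At the node we have $\pi^*s=uv$, with $\mathcal E_I=\{u=0\}$. Since $f^*y$ vanishes on $\mathcal E_I$, we can write $f^*y=uy'$. Both $u$ and $f^*y$ restrict to local coordinates on $\Gamma$, so $y'$ is a unit. Thus $(\pi^*s,f^*y)=(u)$. ∎

**Proposition 5.2.** *For $n\ge2^{m+2}-1$ there is a nondegenerate torsor $T\to\overline M_{0,n}$ with the following property. For every partition $A\cup B$ of the boundary components of $\overline M_{0,m+3}$, a twist and shift of $h(\overline M_{0,m+3}-A,B)$ is a direct summand of $h(T)$ in $\mathrm{DM}(\mathbb Q)$.*

*Proof.* Form $P$ and $\widehat P$ as in §3, using the data of Lemma 5.1. First let $n=m+3+r=2^{m+2}-1$, and label the $r$ extra markings by the sets $I$.

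Forgetting all the extra markings except the one labelled $I$ gives a morphism $\overline M_{0,n}\to\mathcal C\to C_I$ over $V$. Together these define a morphism
$$\psi:\overline M_{0,n}\longrightarrow P.$$
It is birational, since it is an open immersion on $M_{0,n}$. Put $T=\psi^*\widehat P$.

The map $T\to\widehat P$ is proper and birational between smooth varieties. Pullback followed by pushforward is the identity, so $h(\widehat P)$ is a summand of $h(T)$. Now apply Proposition 3.2.

The Chern classes defining $\widehat P$ are independent, by the projective bundle and blow-up formulas. Since $\psi^*$ is injective, $T$ is nondegenerate. For larger $n$, pull $T$ back along a forgetful map. Such a map has a section, so both properties persist. ∎

## 6. Proof of Theorem B

### The action

Let $\mathrm{DMT}(\mathbb Z)\subset\mathrm{DM}(\mathbb Z)$ be the stable $\infty$-category generated by the Tate objects. By Borel's theorem, $\operatorname{Hom}(\mathbf 1,\mathbf 1(p)[q])$ vanishes unless $p=q=0$, or $q=1$ and $p\ge3$ is odd. So this category has a $t$-structure with heart $\mathrm{MT}(\mathbb Z)$ [Le, DG]. The same vanishing shows that the canonical symmetric monoidal functor
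$$D^b(\mathrm{MT}(\mathbb Z))\longrightarrow\mathrm{DMT}(\mathbb Z)$$
is an equivalence. Under this equivalence, Betti realization is the derived functor of the Betti fibre functor. Hence $G(K)$ acts by symmetric monoidal automorphisms on Betti realization with coefficients in $K$.

The scheme $\overline M_{0,n}$ is proper over $\mathbb Z$. Its strata are products of spaces $M_{0,l}$, each of which is obtained by repeatedly removing disjoint sections from an affine line. By localization, $h(\overline M_{0,n})$ lies in $\mathrm{DMT}(\mathbb Z)$. Every torsor $T$ over $\overline M_{0,n}$ extends over $\mathbb Z$, and $h(T)\in\mathrm{DMT}(\mathbb Z)$ by (T2). In particular $H^*(T)\in\mathrm{MT}(\mathbb Z)$.

These motives are commutative algebras, and their Betti realizations are the Sullivan algebras $A_{PL}$ [Iw]. Thus $G(K)$ acts on $A_{PL}(\overline M_{0,n})\otimes K$ and $A_{PL}(T)\otimes K$ in the homotopy category. The actions commute with pullback and induce the usual actions on cohomology.

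### A generating family

Let $U=\mathbb P^1\setminus\{0,1,\infty\}$, and let $\Delta\subset U^m$ be the union of all the diagonals $z_i=z_j$.

**Proposition 6.1.** *The Tannakian subcategory of $\mathrm{MT}(\mathbb Q)$ generated by the objects $H^m(U^m,\Delta)$, $m\ge1$, contains $\mathrm{MT}(\mathbb Z)$.*

We use the motivic fundamental groupoid of $U$ [DG]. Write $\Pi_x$ for the fundamental group at $x\in U(\mathbb Q)$. Write $\Pi_0$ for the fundamental group at the standard tangential base point at $0$. We need the following facts.

**(a)** [DG, §3; due to Beilinson.] Let
$$Z_x=\{z_1=x\}\cup\{z_1=z_2\}\cup\dots\cup\{z_{m-1}=z_m\}\cup\{z_m=x\}\subset U^m.$$
Let $\mathsf s=\{0\le t_1\le\dots\le t_m\le1\}$. There is a morphism of motives $H^m(U^m,Z_x)\to\mathcal O(\Pi_x)$ which sends $\xi$ to the function $\lambda\mapsto\langle\xi,\lambda^m_*\mathsf s\rangle$ on loops $\lambda$.

**(b)** [DG, §§4–5.] The algebra $\mathcal O(\Pi_0)$ is an ind-object of $\mathrm{MT}(\mathbb Z)$. Its de Rham realization is the graded dual of $\mathbb Q\langle e_0,e_1\rangle$. Let $\mathbb G_m\ltimes\mathcal U$ be the de Rham Tannakian group of $\mathrm{MT}(\mathbb Z)$. A homogeneous element $\delta\in\operatorname{Lie}\mathcal U$ of degree $d\ge3$ acts on $\mathbb Q\langle e_0,e_1\rangle$ by a derivation
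$$D_f:\quad e_0\mapsto0,\qquad e_1\mapsto[e_1,f].$$
Here $f$ is the Lie polynomial of degree $d$ that gives the action of $\delta$ on the canonical de Rham path from $0$ to $1$.

**(c)** [Br.] If $\delta\ne0$, then $f\ne0$.

*Proof of Proposition 6.1.* Let $\mathrm{Cl}\subset\mathcal O(\Pi_x)$ be the subobject of conjugation-invariant functions. Conjugation by paths is motivic, so $\mathrm{Cl}$ is independent of the base point. In particular, it is also a subobject of $\mathcal O(\Pi_0)$.

The de Rham realization of $\mathrm{Cl}$ consists of the functionals that vanish on commutators in $\mathbb Q\langle e_0,e_1\rangle$. It is spanned by $1$ and the cyclic sums of iterated integrals of $\omega_0=dz/z$ and $\omega_1=dz/(z-1)$.

**Step 1: $\mathrm{Cl}$ is an ind-object of the subcategory in question.** Put $\Delta_x=\Delta\cup\bigcup_i\{z_i=x\}$. Cyclic permutations $c$ of the coordinates act on the pair $(U^m,\Delta_x)$. Consider the morphism of motives
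$$\Phi_m:\ H^m(U^m,\Delta_x)\xrightarrow{\ \sum_c\operatorname{sgn}(c)\,c^*\ }H^m(U^m,\Delta_x)\longrightarrow H^m(U^m,Z_x)\longrightarrow\mathcal O(\Pi_x).$$
We have $\Phi_m(\xi)(\lambda)=\langle\xi,\lambda^m_*O\rangle$, where $O=\sum_c\operatorname{sgn}(c)\,c_*\mathsf s$.

In $(\mathbb R/\mathbb Z)^m$, the chain $O$ is the oriented region of cyclically ordered tuples. Its boundary lies in the diagonals. So $\Phi_m(\xi)$ depends only on the image of $\xi$ in $H^m(U^m,\Delta)$. Therefore $\operatorname{im}\Phi_m$ is a subquotient of $H^m(U^m,\Delta)$.

The holomorphic $m$-form $\omega_{i_1}(z_1)\wedge\dots\wedge\omega_{i_m}(z_m)$ vanishes on $\Delta_x$ and so defines a relative class. The map $\Phi_m$ sends this class to the corresponding cyclic sum of iterated integrals. Hence $\mathrm{Cl}\subset\mathbb Q+\sum_m\operatorname{im}\Phi_m$.

**Step 2: $\mathbb G_m\ltimes\mathcal U$ acts faithfully on $\mathrm{Cl}$.** Since $\mathrm{Cl}$ contains $H^1(U)=\mathbb Q(-1)^2$, the kernel lies in $\mathcal U$. The kernel is normal, so its Lie algebra is graded. Let $\delta$ be a homogeneous element of this Lie algebra, of degree $d$, and let $f$ be as in (b). Then $D_f$ sends every word to a sum of commutators.

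Take $N>d$ and apply $D_f$ to $e_0^Ne_1^N$. We obtain
$$e_0^Ne_1^Nf=e_0^Nf\,e_1^N\qquad\text{in the vector space with basis the cyclic words.}$$
As $w$ runs over the words of length $d$, the cyclic words $e_0^Nw\,e_1^N$ are distinct. Indeed, each has a unique maximal run of at least $N$ letters $e_0$, and reading from the start of this run recovers $w$.

If $w$ contains $e_1e_0$, then the cyclic word $e_0^Nw\,e_1^N$ does not contain $e_0^Ne_1^N$. Every cyclic word on the left side does. So no such $w$ occurs in $f$, and $f$ is a linear combination of the words $e_0^pe_1^{d-p}$.

These words are linearly independent in the commutative polynomial ring. A Lie polynomial of degree at least two maps to zero in that ring. Hence $f=0$, and $\delta=0$ by (c).

The kernel is pro-unipotent with zero Lie algebra, so it is trivial. Thus $\mathrm{Cl}$ generates $\mathrm{MT}(\mathbb Z)$, and Step 1 completes the proof. ∎

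### Proof of Theorem B(1)

Consider the forgetful map $\overline M_{0,m+3}\to(\overline M_{0,4})^m=(\mathbb P^1)^m$. Let $A$ be the preimage of the complement of $U^m$, and let $B$ be the union of the other boundary components.

The map $\overline M_{0,m+3}\setminus A\to U^m$ is proper and is an isomorphism over $U^m\setminus\Delta$. The preimage of $\Delta$ is $B\setminus A$. Therefore
$$H^m(\overline M_{0,m+3}-A,B)\cong H^m(U^m,\Delta).$$
By Proposition 5.2, a Tate twist of this motive is a summand of $H^*(T)$ for a nondegenerate torsor $T$ over $\overline M_{0,n}$, whenever $n\ge2^{m+2}-1$. Trivial torsors supply $\mathbb Q(-1)$. We saw above that every $H^*(T)$ lies in $\mathrm{MT}(\mathbb Z)$. Now apply Proposition 6.1. ∎

### Proof of Theorem B(2)

Write $A(-)=A_{PL}(-)\otimes K$. Suppose that $\gamma$ acts trivially on $A(X)$, where $X=\overline M_{0,n}$. Let $\tau:T\to X$ be a nondegenerate torsor of rank $s$. Then
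$$A(T)\simeq A(X)\otimes^{\mathbb L}_{K[c_1,\dots,c_s]}K .$$
So there is a fibre sequence of derived mapping spaces
$$\operatorname{Map}(A(T),A(T))\to\operatorname{Map}(A(X),A(T))\to\operatorname{Map}(K[c_1,\dots,c_s],A(T)).$$
The base has fundamental group $H^1(T,K)^s=0$. Hence the first map is injective on $\pi_0$. We have $\gamma\circ\tau^*=\tau^*\circ\gamma=\tau^*$ in the homotopy category. It follows that $\gamma$ acts trivially on $A(T)$, and so on $H^*(T,K)$.

Suppose that this happens for infinitely many $n$. Then $\gamma$ acts trivially on $\mathbb Q(-1)\subset H^2(X)$. By the proof of (1), it acts trivially on every $H^m(U^m,\Delta)$. Proposition 6.1 gives $\gamma=1$. ∎

## 7. Proof of Theorem C

We use real mixed Hodge diagrams as in [M1]. Such a diagram $\mathcal A$ consists of filtered commutative dg algebras $(\mathcal A_{\mathbb R},W)$ and $(\mathcal A_{\mathbb C},W,F)$, joined by a chain of comparison quasi-isomorphisms. The differentials are strict for $W$ and $F$. We write $\mathcal A(X)$ for the diagram of a complex variety [NA]. A real mixed Hodge structure is *split* if it is a direct sum of pure ones.

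A compact Kähler manifold is *strongly formal* if its bigraded algebra of forms, with $\partial$ and $\bar\partial$, is connected to an algebra with zero differentials by a chain of morphisms that induce isomorphisms on Bott–Chern and Aeppli cohomology [MS].

**Lemma 7.1.** *Let $X$ be a complex projective variety such that $H^1(X)=0$ and each $H^i(X)$ is pure of weight $i$. Let $T\to X$ be a nondegenerate torsor. Suppose that $X$ is mixed Hodge formal over $\mathbb R$, or that $X$ is smooth and strongly formal. Then $H^*(T,\mathbb R)$ is split.*

*Proof.* Let $\mathcal A$ be a diagram with $H^1(\mathcal A)=0$. Let $c_1,\dots,c_s$ be real classes in $W_2H^2\cap F^1H^2$. In each component $A$ of $\mathcal A$, choose cocycles $z_j$ representing the $c_j$ and form
$$A\otimes\Lambda(u_1,\dots,u_s),\qquad \deg u_j=1,\quad du_j=z_j.$$

Another choice $z_j+db_j$ gives an isomorphic complex, through $u_j\mapsto u_j+b_j$. Since $H^1=0$, the element $b_j$ is unique up to a coboundary $df_j$. The substitution $u_j\mapsto u_j+df_j$ is chain homotopic to the identity, through $f_j\,\partial/\partial u_j$. The cohomology of the complex is therefore canonically independent of the choices, and it is functorial. In particular, the comparison maps identify these cohomologies for all the components. We call the resulting graded real vector space $\operatorname{Kos}(\mathcal A,c)$.

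In $\mathcal A_{\mathbb R}$, choose $z_j\in W_2$ and give $u_j$ weight $2$. In $\mathcal A_{\mathbb C}$, choose $z_j\in F^1$ and give $u_j$ Hodge filtration $1$. This defines $W$ on $\operatorname{Kos}(\mathcal A,c)$ and $F$ on its complexification. These filtrations do not depend on the choices, because strictness allows us to take $b_j$ in $W_2$ or $F^1$ respectively.

A quasi-isomorphism of diagrams is a quasi-isomorphism on each $W_p$ and each $F^p$. Filtering by the number of factors $u_j$, we see that it induces an isomorphism on $\operatorname{Kos}$ which identifies both filtrations.

Now let the $c_j$ be the Chern classes defining $T$. With compatible resolutions and compactifications, $T\to X$ induces a morphism $\mathcal A(X)\to\mathcal A(T)$. In $\mathcal A(T)$ we may take $z_j=0$ and send $u_j$ to $0$. This gives a real map preserving $W$ and $F$:
$$\operatorname{Kos}(\mathcal A(X),c)\longrightarrow\operatorname{Kos}(\mathcal A(T),0)\longrightarrow H^*(T,\mathbb R).\tag{2}$$
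On the underlying algebras, this map sends $u_j$ to a primitive of $z_j$ on $T$. Such a primitive is unique up to a coboundary, since $H^1(T)=0$. So (2) is induced by the standard model of a principal torus bundle, and it is bijective.

Suppose that $X$ is mixed Hodge formal over $\mathbb R$. Then the source of (2) is the cohomology of a complex $H^*(X)\otimes\Lambda(u)$ of split Hodge structures, so it is split. A bijective morphism of mixed Hodge structures is an isomorphism. This proves the first case.

Suppose that $X$ is strongly formal. Every algebra in the defining chain satisfies the $\partial\bar\partial$-lemma. Its differential is therefore strict for $F$ and $\bar F$, as well as for the canonical filtration $W$. Apply the construction above over $\mathbb C$ with these three filtrations.

The source of (2) then has a bigrading that splits $W$, $F$ and $\bar F$ simultaneously, so it is a split complex mixed Hodge structure. The map (2) is real, so it also preserves $\bar F$. It is thus an isomorphism of complex mixed Hodge structures. Hence
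$$H^*(T,\mathbb C)=\bigoplus_{p,q}F^p\cap\bar F^q\cap W_{p+q},$$
which says that $H^*(T,\mathbb R)$ is split. ∎

Let $\mathsf c\subset\overline M_{0,6}(\mathbb R)$ be the closure of the cell $0<z_1<z_2<z_3<1$. It is an associahedron. Let $B$ be the union of the nine boundary divisors containing its facets. Let $A$ be the union of the other sixteen boundary divisors, which are disjoint from $\mathsf c$.

**Lemma 7.2.** *The mixed Hodge structure $H=H^3(\overline M_{0,6}-A,B)$ is not split over $\mathbb R$.*

*Proof.* The cell $\mathsf c$ defines a rational linear form on $H$. By [GM], the logarithmic form
$$\omega=\frac{dz_1}{1-z_1}\wedge\frac{dz_2}{z_2}\wedge\frac{dz_3}{z_3}$$
has no pole along $B$, and $\int_{\mathsf c}\omega=\zeta(3)$. It defines a class in
$$F^3H_{\mathbb C}=H^0\big(\Omega^3(\log(A+B))(-B)\big)=H^0\big(\Omega^3(\log A)\big).$$
This space injects into $H^3(M_{0,6},\mathbb C)$, because global logarithmic forms inject into the cohomology of the complement. The image of $[\omega]$ lies in $(2\pi i)^3H^3(M_{0,6},\mathbb Q)$, so it is purely imaginary.

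Suppose that $H$ is split over $\mathbb R$. Its weight-graded pieces are of Tate type, so $F^3$ is then stable under conjugation. The class $[\omega]+\overline{[\omega]}$ lies in $F^3$ and restricts to zero on $M_{0,6}$. It is therefore zero. But its value on $\mathsf c$ is $2\zeta(3)\ne0$. ∎

### Genus zero

Take $m=3$ in Proposition 5.2. For $n\ge31$ we get a nondegenerate torsor $T\to\overline M_{0,n}$ whose cohomology has a Tate twist of $H$ as a summand. By Lemma 7.2, $H^*(T,\mathbb R)$ is not split. By Lemma 7.1, $\overline M_{0,n}$ is neither mixed Hodge formal over $\mathbb R$ nor strongly formal. In particular, it is not mixed Hodge formal over $\mathbb Q$.

For $\overline M_{0,n}$, mixed Hodge formality is equivalent to mixed Hodge coformality [M1, §5.1]. So it is not mixed Hodge coformal either.

### Positive genus

Let $g\ge1$ and $n\ge31$, and keep the torsor $T$ above. In the smooth stack $\overline{\mathcal M}_{g,n-1}$, consider the divisor
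$$D\cong\overline{\mathcal M}_{g,1}\times\overline M_{0,n}$$
of curves with a rational tail carrying all the markings. For $J\subsetneq\{1,\dots,n-1\}$ with $|J|\ge2$, the boundary divisor $\delta_{0,J}$ restricts on $D$ to $\overline{\mathcal M}_{g,1}\times D_J$. The $D_J$ generate $\operatorname{Pic}\overline M_{0,n}$. So there is a torsor $T_1\to\overline{\mathcal M}_{g,n-1}$ with
$$T_1|_D=\overline{\mathcal M}_{g,1}\times T.$$
Let $T_2$ be its pullback to the universal curve $p:\overline{\mathcal M}_{g,n}\to\overline{\mathcal M}_{g,n-1}$.

We have $p^{-1}D=E\cup E'$, where $E$ and $E'$ are smooth and meet transversally along a section over $D$. Pull this configuration back to $T_1$. We obtain morphisms of mixed Hodge structures
$$H^*(T_1|_D)(-1)\xrightarrow{\ \iota_{E*}\,p_E^*\ }H^{*+2}(T_2)\xrightarrow{\ p_{E'*}\,\iota_{E'}^*\ }H^*(T_1|_D)(-1).$$
Their composite is the identity, because $E\cap E'$ is a section. Hence $H^*(T)(-1)$ is a summand of $H^{*+2}(T_2)$, and $H^*(T_2,\mathbb R)$ is not split.

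Replace the line bundles defining $T_2$ by powers that descend to the coarse space $\overline M_{g,n}$. By (T3), the resulting torsor over $\overline M_{g,n}$ has the same rational cohomology as $T_2$. Its Chern classes are independent, because they are independent on $D$ and $p^*$ is injective. Finally, $\overline M_{g,n}$ is projective with pure cohomology, and $H^1(\overline M_{g,n})=0$ [AC]. Lemma 7.1 shows that it is not mixed Hodge formal over $\mathbb R$. ∎
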